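# Random walk on the uniform infinite planar triangulation converges to Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on the uniform infinite planar triangulation (UIPT) converges to $\sqrt{8/3}$-Liouville Brownian motion. The convergence is quenched, is locally uniform in the starting point, and keeps the time parametrization, with an exactly linear time scale. We also prove a local limit theorem, logarithmic growth of the effective resistance, and convergence of Tutte embeddings to Liouville quantum gravity. These results are cases of a universality theorem for graphs encoded by random walks, which covers every $\gamma\in(0,2)$.

## 1. Introduction

Random walk on a large random planar map is expected to converge to Liouville Brownian motion (LBM) [GRV, Be], the diffusion of Liouville quantum gravity (LQG). The central case is that of uniform maps such as the UIPT [AS]. The best previous results are the following.

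- **Mated-CRT maps.** These maps are built directly from LQG. The walk converges modulo time change [GMS21], and to LBM with a time scale known up to constants [BG].
- **Tree-weighted maps.** Holden [H] proved convergence of the Tutte embedding, and of the walk modulo time change. She lists other walk-encoded maps and the time parametrization as future directions. Holden and Yu [HY] treat circle packing and uniformization.
- **Self-dual models.** OpenAI [O1, O2] proved that stationary walks on tree-weighted and FK–Ising spheres converge to LBM with a linear clock.
- **Uniform triangulations.** Convergence to LQG is known under the Cardy embedding [HS23] and under circle packing [HWWM]. For the walk on the UIPT one knows recurrence [GN], polylogarithmic bounds on the resistance [GM], and the return and displacement exponents [GM, L, GH].

To my knowledge, convergence to LBM was not known for any uniform planar map, and a local limit theorem was not known for any of these models.

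### 1.1 Sewn graphs

Let $(\omega_i)_{i\in\mathbb Z}$ be i.i.d. letters from a finite alphabet. The letter $a$ has probability $p_a>0$ and carries a step $\xi_a\in\mathbb Z^2$. Assume that the step has mean zero and invertible covariance, and write its correlation as $-\cos(\pi\gamma^2/4)$ with $\gamma\in(0,2)$. Let $S=(S^1,S^2)$ be the walk with $S_0=0$ and $S_i-S_{i-1}=\xi_{\omega_i}$.

A *sewn graph* is a multigraph $M=\bigcup_i K_i$ built from $\omega$ in a measurable, shift-equivariant way. The *tiles* $K_i$ are connected subgraphs. For some constant $b$, each tile has between $1$ and $b$ edges, and each edge lies in at most $b$ tiles. With $T(v)=\{i:v\in K_i\}$, we require:

- **(S1)** If $i<j$ and, for some $k\in\{1,2\}$, $S^k_l>\max(S^k_i,S^k_j)$ for all $i<l<j$, then $K_i$ and $K_j$ share a vertex. This includes the case $j=i+1$.
- **(S2)** Call $i\le j$ *$k$-linked* if $\max(S^k_i,S^k_j)\le\min_{[i,j]}S^k+b$. Each set $T(v)$ is connected through links.
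- **(S3)** The subgraph induced by the vertices with $T(v)\subset[i,j]$, together with their sets $T(v)$, is determined by $\omega_i,\dots,\omega_{j+1}$.
- **(S4)** $\max_{v\in K_0}|T(v)|$ has finite moments of all orders.

In the first three examples, $S^1$ and $S^2$ are the heights of two infinite stacks, and the listed steps are equally likely.

**The loopless UIPT** ($\gamma=\sqrt{8/3}$). The steps $(1,0)$ and $(0,1)$ push a new entry onto stack 1 or stack 2. The step $(-1,-1)$ pops both stacks. It identifies the more recently pushed of the two popped entries with the new top of the opposite stack. Vertices are classes of entries, and $K_i$ is one edge joining the two tops after step $i$. This is the bijection of [BHS], and $M$ rooted at $K_0$ is the UIPT.

An entry returns to the top after each excursion of its stack, and identified entries are on top at consecutive times. This gives (S1) and (S2). Two popped entries can be compared once one of them was pushed inside the window, which gives (S3). Finally, $|T(v)|=\deg v$, and the root degree has an exponential tail [AS].

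**Bipolar-oriented triangulations** ($\gamma=\sqrt{4/3}$) [KMSW]. The step $(0,1)$ pushes a new vertex onto stack 2, the step $(1,-1)$ moves the top of stack 2 to stack 1, and $(-1,0)$ pops stack 1. Again $K_i$ joins the two tops. The axioms hold as above, since a vertex is on top of each stack a geometric number of times.

**Tree-weighted maps** ($\gamma=\sqrt2$) [Sh]. The steps are $(\pm1,0)$ and $(0,\pm1)$, and the vertices are the entries of stack 1. Each matched pair of an up-step and a down-step gives an edge, which joins the tops of stack 1 after the two steps. This edge is the tile of both steps. The set $T(v)$ consists of the times when $v$ is on top and their matched partners, and the axioms follow.

**Every $\gamma$.** For any step distribution, take the vertex set $\mathbb Z$, join the pairs $i,j$ appearing in (S1), and let $K_i$ be the star of $i$. This is a sewn graph of bounded degree.

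### 1.2 Results

Let $h$ be a $\gamma$-quantum cone in the circle-average embedding, with area measure $\mu$. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by $\mu$, with $\eta(0)=0$. Let $Z$ be its boundary length process, normalized to have the covariance of one step.

For each $n$, couple a copy of $M$ with $(h,\eta)$ in any way such that $n^{-1/2}S_{\lfloor n\cdot\rfloor}\to Z$ locally uniformly in probability. Draw the vertex $v$ at
$$\phi_n(v)=\eta(\min T(v)/n).$$

Let $X$ be the walk on $M$ that jumps at rate one along a uniform half-edge. Let $\mathcal B$ be LBM for $\mu$, normalized so that $u(x)=\mathbf E_x\int_0^{\tau_U}\psi(\mathcal B_t)\,dt$ solves $-\frac12\Delta u=\psi\mu$. Bold $\mathbf P$ and $\mathbf E$ refer to laws given the environment. Let $o$ be a vertex of $K_0$. Let $\alpha$ be the mean number of edges whose first tile is $K_0$, so $\alpha=1$ for the UIPT.

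**Theorem 1.** For every sewn graph there is a deterministic $\mathsf s\in(0,\infty)$ with the following properties. The limits in (a) and (b) hold in probability, uniformly over vertices drawn in any compact set.

**(a) Invariance principle.** The Prokhorov distance on Skorokhod space between the law of $(\phi_n(X_{nt}))_{t\ge0}$ under $\mathbf P_x$ and the law of $(\mathcal B_{\mathsf st})_{t\ge0}$ under $\mathbf P_{\phi_n(x)}$ tends to $0$.

**(b) Local limit theorem.** Let $\mathbf p$ be the continuous heat kernel of $\mathcal B$ with respect to $\mu$. For each $t>0$,
$$\frac{n\,\mathbf P_x(X_{nt}=y)}{\deg y}-\frac1{2\alpha}\,\mathbf p_{\mathsf st}(\phi_n(x),\phi_n(y))\to0 .$$
In particular, $n\,\mathbf P_o(X_n=o)/\deg o$ converges in law to a positive finite random variable.

**(c) Resistance.** The effective resistance from $o$ to the vertices at graph distance $r$, divided by $\log r$, is tight in $(0,\infty)$ as $r\to\infty$.

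The *Tutte embedding* of the part of a planar map enclosed by a simple cycle places the cycle in order on the unit circle, spaced by harmonic measure from $o$. It then extends this placement harmonically.

**Corollary 2.** Let $M$ be the UIPT or the bipolar-oriented triangulation, and let $U\ni0$ be a bounded Jordan domain. Let $C_n$ be simple cycles whose drawings converge in probability to $\partial U$, as based counterclockwise loops modulo parametrization. Let $F:U\to\mathbb D$ be the Riemann map fixing $0$ and sending the base point to $1$, extended continuously to $\mathbb C$.

Then the uniform distance between $F\circ\phi_n$ and the Tutte embedding of the part enclosed by $C_n$ tends to $0$ in probability. Hence the embedded degree measure, divided by $2n$, converges to the LQG measure $F_*(\mu|_U)$.

We work in infinite volume and do not compute $\mathsf s$. Models without an i.i.d. finite-step encoding are not covered.

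**Method and credit.** We first compare the discrete and Euclidean Dirichlet energies through a weight with bounded moments. A zero–one law then shows that every subsequential limit of the energy is $\sigma\int|\nabla u|^2$. Subadditivity shows that $\sigma$ is unique. The proof of Theorem 1 uses neither duality nor planarity of $M$.

Several ingredients come from earlier work:

- The comparison with SLE cells through a strong coupling is from [GHS20, GM].
- The role of $\operatorname{diam}^2/\operatorname{area}$ is from [GMS22].
- The coupling of Section 4, and the idea of comparing Lebesgue-typical with $\mu$-typical points, are Holden's [H]. Lemma 4 replaces her construction of a walk on the $0$-quantum cone.
- Triviality of germs is also used to study limiting energies in [O1], where planar duality fixes the constant.

## 2. Continuum facts

The constants $c,C>0$ may change from line to line. Write $B_r=B_r(0)$ and $Q=2/\gamma+\gamma/2$. A similarity is a map $z\mapsto az+a'$ with $a\neq0$. We use the following known results.

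**(F1) Mating of trees** [DMS, GHMS]. The process $Z$ is a Brownian motion, and $(h,\eta)$ is a measurable function of $Z$ and an independent uniform rotation. The joint law of $Z$ and of $\eta$ modulo similarities is invariant under time shifts and Brownian scaling. The curve $\eta$ is proper. Its fibres are the classes of the equivalence relation generated by
$$Z^k_s=Z^k_t=\min_{[s,t]}Z^k,\qquad k\in\{1,2\}.\tag{1}$$

**(F2) The field** [DMS]. On $\mathbb D$, the field $h$ is $-\gamma\log|\cdot|$ plus a whole-plane Gaussian free field (GFF) with mean zero on $\partial\mathbb D$. There are random radii $R_\beta$, tending to infinity with $\beta$, such that $h(R_\beta\cdot)+Q\log R_\beta-\gamma^{-1}\log\beta$ has the law of $h$.

**(F3) Locality** [MS], [GMS19, §2], [HS18, §2]. The unparametrized curve is independent of $h$, and its law is invariant under similarities. A fixed point $z$ is a.s. hit at a single time $\tau_z$. The curve is built from an auxiliary GFF $h^{\rm IG}$. Its segments, with their parametrizations and their increments of $Z$, are determined by $(h,h^{\rm IG})$ in a neighbourhood of the segment, covariantly under coordinate changes. The germ $\sigma$-field of a GFF at a point is trivial.

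**(F4) Estimates.** Each of the following holds with probability at least $1-C\varepsilon^c$.

1. For all $r\le\varepsilon$ and $x\in B_{0.9}$, $r^C\le\mu(B_r(x))\le r^c$. This follows from the standard moment bounds; see [RV].
2. Every segment of $\eta$ in $\mathbb D$ of diameter $r\le\varepsilon$ contains a ball of radius $r^{1+\zeta}$. Here $\zeta>0$ is arbitrary, and only $C$ depends on it [GHM, Proposition 3.4 and Remark 3.9].
3. For fixed $x$ and $r$, the maximal segment through $x$ that stays in $B_r(x)$ covers $B_{\varepsilon r}(x)$ [HS18, Proposition 6.2].
4. $\eta^{-1}(\mathbb D)\subset[-1/\varepsilon,1/\varepsilon]$. This follows from item 3 and the polynomial growth of $\mu(B_R)$; see [GHS19, Appendix A].

By items 1 and 2, with probability at least $1-C\varepsilon^c$,
$$\text{every segment of duration }s\le\varepsilon\text{ meeting }B_{0.8}\text{ has diameter in }[s^C,s^c].\tag{2}$$

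Let $I$ be a compact interval. By (F3), $\partial\eta(I)$ has zero area. Since $\eta$ is parametrized by $\mu$, interior points of $\eta(I)$ are visited only at interior times of $I$.

**Changing the coupling.** Suppose the same words are coupled with both $(h,\eta)$ and $(h',\eta')$, and their rescaled walks approach both $Z$ and $Z'$. Apply Lusin's theorem to the function in (F1). It shows that, after a rotation, any Polish-valued measurable function of $(h,\eta)$ is close in probability to the same function of $(h',\eta')$. It therefore suffices to prove Theorem 1 for one coupling.

## 3. The surface seen from a fixed point

Dirichlet energy is carried by Lebesgue-typical points, while the law of the word is known at $\mu$-typical points. This section compares the two.

Let $W=(W^a)$ be a standard Brownian motion indexed by the alphabet, with $Z=\sum_a\sqrt{p_a}\,\xi_aW^a$. Take its component orthogonal to $Z$ to be independent of $(h,\eta)$. Let $\mathcal D$ be an independent stationary system of nested dyadic intervals, of lengths $2^j$, $j\in\mathbb Z$. Let $J_z(\varepsilon)$ be the interval containing $\tau_z$ in an independent uniformly shifted grid of mesh $\varepsilon$. When $\varepsilon$ is a power of two, we use the grid of $\mathcal D$.

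For an interval $J$, let $J^*$ be the concentric interval nine times as long. The *view* $V(J)$ consists of $\eta|_{J^*}$ modulo similarities and the increments of $W$ on $J^*$, rescaled so that $J$ becomes $[0,1]$. For deterministic $J$, its law $\mathsf P$ does not depend on $J$. The *pointed view* $V_z^\bullet(\varepsilon)$ is $V(J_z(\varepsilon))$ together with the relative position of $\tau_z$.

**Lemma 3.** For $z\in B_{1/2}$, $L\ge2$, $\varepsilon\le L^{-2}$ and every measurable set $E$,
$$\mathbb P(V_z^\bullet(\varepsilon)\in E)\le C\Big(L^{-c}+\sup_{x\in B_{1/2}}\mathbb P(V_x^\bullet(1/L)\in E)\Big)^c .$$

*Proof.* Write $h_r(z)$ for the circle average. Let $r$ be the largest radius at most $1/4$ with $h_r(z)+Q\log r\le\gamma^{-1}\log(L\varepsilon)$. It is positive because $Q>\gamma$. Since $L\varepsilon\le1/L$, equality holds except with probability $CL^{-c}$.

Put $\tilde h=h(z+r\cdot)-h_r(z)$. When equality holds, $\mu(z+rA)=L\varepsilon\,\mu_{\tilde h}(A)$. So $V^\bullet_z(\varepsilon)$ is the pointed view of $\tilde h$ at $0$ with mesh $1/L$.

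The radius $r$ is a stopping time for the circle-average process. Given $r$, the field $\tilde h|_{\mathbb D}$ is therefore a normalized whole-plane GFF plus $-\gamma\log|\cdot-y|+\gamma\log^+|y|$, where $y=-z/r$.

We compare it with $h^x=h(x+\cdot/4)-Q\log4$. Take $x=-y/4$ if $|y|<3/2$, and $x=3/8$ otherwise. On $\mathbb D$ the two fields have the same logarithmic singularity, or none. Apart from it, each is a zero-boundary GFF plus an independent harmonic function, whose supremum on $B_{3/4}$ has uniformly Gaussian tails.

Let $P_1$ and $P_2$ be the laws of the two fields on $B_{1/2}$. Condition on the harmonic parts, and apply the Cameron–Martin formula and Cauchy–Schwarz. For every $\lambda\ge1$ this gives
$$P_1(E')\le Ce^{-c\lambda^2}+Ce^{C\lambda^2}P_2(E')^{1/2}.$$
Optimizing over $\lambda$ gives $P_1(E')\le CP_2(E')^c$. The same holds after adjoining independent data with a common law.

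Let $E'$ be the event that the curve on $J^*$ leaves $B_{1/3}$ or that the pointed view lies in $E$. By (F3), it depends only on the field in $B_{1/2}$ and on such independent data. By (2), $P_2(E')\le CL^{-c}+\mathbb P(V^\bullet_x(1/L)\in E)$. ∎

**Lemma 4 (transfer).** For all $z\in B_{1/2}$, $\varepsilon>0$ and $E$, we have $\mathbb P(V(J_z(\varepsilon))\in E)\le C\,\mathsf P(E)^c$.

*Proof.* Suppose $\mathsf P(E)\le L^{-4}$. For $\varepsilon\ge L^{-2}$, a union bound over grid intervals bounds the probability by
$$\mathbb P(|\tau_z|>L)+(2L^3+2)L^{-4}\le CL^{-c}.$$
For smaller $\varepsilon$, apply Lemma 3. ∎

**Lemma 5.** The following hold uniformly for $z\in B_{1/2}$, $\lambda\ge2$ and $J=J_z(\varepsilon)$ with $\varepsilon\le1$ dyadic.

(a) The ratio $\operatorname{diam}(\eta(J))^2/\operatorname{area}\eta(J)$ has bounded moments of all orders.

(b) With probability at least $1-C\lambda^{-c}$, all intervals $J'\subset J$ of length $\varepsilon/\lambda$ satisfy $\lambda^{-C}\le\operatorname{diam}\eta(J')/\operatorname{diam}\eta(J)\le\lambda^{-c}$.

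(c) With probability at least $1-C\lambda^{-c}$, $\operatorname{dist}(z,\partial\eta(J))\ge\lambda^{-1}\operatorname{diam}\eta(J)$.

*Proof.* By Lemma 4, it suffices to prove (a) and (b) for $J=[0,\lambda^{-A}]$, with any $A>0$ we choose. Part (b) follows from (2) with $A$ small. For (a), take $A$ large and then $\zeta$ small in (F4). The ratio is then at most $\lambda^{2AC\zeta}\le\lambda$, except with probability $C_A\lambda^{-cA}$.

For (c), let $L$ be a power of two. We show that the ratio of distance to diameter is at least $L^{-C}$ with probability at least $1-CL^{-c}$.

First let $\varepsilon=1/L$. With that probability, $J\supset[\tau_z-L^{-2},\tau_z+L^{-2}]$, $\operatorname{diam}\eta(J)\le1$, and $\mu(B_r(z))<L^{-2}$ for $r=L^{-C}$. Item 3 of (F4) then gives $\eta(J)\supset B_{r/L}(z)$.

Lemma 3 extends the claim to $\varepsilon\le L^{-2}$. For general $\varepsilon$, apply it to $J_z(\varepsilon L^{-2})\subset J$ and use (b). ∎

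## 4. The coupling

Fix $n$. We place each letter $a$ at the points of a Poisson process of rate $np_a$, constructed from $W^a$. We omit $a$ from the notation. For $J\in\mathcal D$, let $N_J$ be the number of points in $J$, and let $\ell=np_a|J|$. Let $Y_J$ be the increment of $W^a$ over $J$ divided by $|J|^{1/2}$. The discrepancy is
$$D_J=N_J-\ell-\sqrt\ell\,Y_J .$$

On intervals of length $2^n$, take independent Poisson counts, independent of $W$. Then split each count between the two halves $J_\pm$, using the binomial quantile transform of $Y_J'=(Y_{J_+}-Y_{J_-})/\sqrt2$. The $Y'_J$ are independent standard normals, so the result is a Poisson process.

Tusnády's inequality [P, Chapter 10] states that
$$\big|N_{J_\pm}-N_J/2\mp\sqrt{N_J}\,Y'_J/2\big|\le1+Y_J'^2/8 .$$
Hence $D_{J_\pm}=D_J/2\pm Y'_J(\sqrt{N_J}-\sqrt\ell)/2+O(1+Y_J'^2)$. Since $|\sqrt{N_J}-\sqrt\ell|\le|Y_J|+|D_J|^{1/2}$, we obtain
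$$|D_{J_\pm}|\le0.6\,|D_J|+C(1+Y_J^2+Y_{J_\pm}^2).\tag{3}$$

Let $\Omega_n^0$ be the event that $\eta^{-1}(\mathbb D)\subset[-\sqrt n,\sqrt n]$, and that $|D|\le1.5^n$ on the intervals of length $2^n$ meeting $[-n,n]$. Its probability tends to one. On $\Omega^0_n$, iterating (3) gives
$$|D_J|\le C\sum_{j\ge0}0.6^j(1+Y^2_{J^{(j)}})\qquad(J\subset[-n,n]),$$
where $J^{(j)}$ is the $j$-th ancestor of $J$.

Apply Lemma 4 to each term of this sum. For $z\in B_{1/2}$, dyadic $\varepsilon\le1$, and each of the nine grid intervals $J$ in $J_z(\varepsilon)^*$, we get
$$\mathbb P(\Omega_n^0,\ |D_J|>x)\le Ce^{-cx}.\tag{4}$$
The same bound holds for intervals in $[-n,n]$ chosen independently of $W$.

The configuration of letters in $J$ is not a function of the view, but it is one of a few such functions. For an integer vector $d=(d_a)$, let $\omega_J^d$ be the configuration obtained by running the splitting in $J$ from the counts $(\lfloor\ell+\sqrt\ell\,Y_J\rfloor+d_a)_+$. It depends only on the increments of $W$ in $J$. The true configuration equals $\omega^d_J$ for some $d$ with $|d_a|\le|D_J|+1$.

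Given its counts, $\omega_J^d$ has independent uniform points. Let $m=n|J|\to\infty$ and $|d|\le m^{1/10}$. Stirling's formula, applied on $\{|Y_J|\le m^{1/10}\}$, gives uniformly over sets $E$ of configurations
$$\mathbb P(\omega^d_J\in E)\le(1+o(1))\,\mathbb P(\text{the Poisson configuration lies in }E)+Ce^{-m^c}.\tag{5}$$
The same holds jointly for a bounded number of non-overlapping intervals.

Let $t_i$ be the time of letter $i$, with $t_0\le0<t_1$. Call $i$ *active* on $[t_i,t_{i+1}]$, and regard $S$ as a function of real time. Let $\mathsf T(v)$ be the set of times at which an index of $T(v)$ is active.

From now on we draw $v$ at $\phi(v)=\eta(\min\mathsf T(v))$. By the law of large numbers, this differs from $\phi_n(v)$ by $o(1)$, locally uniformly. Let $M_I$ be the subgraph induced by the vertices with $\mathsf T(v)\subset I$. By (S3), it is determined by the configuration in $I$.

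## 5. Comparison of energies

For a set $F$ of edges, write $\mathcal E(u;F)=\sum_{vv'\in F}|u(v)-u(v')|^2$, and let $\mathcal E(u)=\mathcal E(u;M)$.

**Cells.** A *cell* is an interval of $\mathcal D$ with length in $(\frac1{2n},\frac1n]$. Its diameter, area and position always refer to its image under $\eta$. Let $H_z$ be the cell containing $\tau_z$.

Two cells are *$k$-adjacent* if they contain times satisfying (1); equal and consecutive cells are adjacent. By (F1), adjacent cells intersect, and the cells meeting a continuum form a connected set under adjacency.

Let $\Gamma^k[s,t]$ be the set of cells meeting $\{u\in[s,t]:Z^k_u\le\max(Z^k_s,Z^k_t)\}$. It is connected, because the endpoints of each gap of this time set satisfy (1).

**Blobs.** Let $\Gamma(v)$ consist of the cells meeting $\mathsf T(v)$, together with $\Gamma^k[t_i,t_j]$ for all $k$-linked $i,j\in T(v)$. For an edge $e=vv'$, put $\Gamma(e)=\Gamma(v)\cup\Gamma(v')$. These sets are connected by (S2). Their images $\hat v$ and $\hat e$ in the plane are called *blobs*. Put $\hat F=\bigcup_{e\in F}\hat e$.

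**Bundles.** There is one *bundle* $\Gamma(e)$ for each edge, and one bundle $\{H,H'\}$ for each pair of adjacent cells. We keep only the bundles lying in the time interval $[-n,n]$. The *range* of a bundle is the number of cells in the smallest interval containing it.

For $k$-adjacent cells $H\le H'$, consider the indices active in $[\min H,\max H']$ for which $S^k_i\le\max_{H\cup H'}S^k$. By (S1), their tiles have connected union. Let $\Pi(\Gamma)$ be the union of these index sets over all adjacent pairs in the bundle $\Gamma$. Its tiles form a connected graph $P(\Gamma)$, which contains every tile active in a cell of $\Gamma$. Put
$$P(H)=\bigcup_{\Gamma\ni H}P(\Gamma).$$
Thus $P(H)$ contains every edge whose bundle contains $H$.

**Weights.** For each $i$, order the bundles with $i\in\Pi(\Gamma)$ by increasing range, breaking ties arbitrarily. Let $\operatorname{rk}(i,\Gamma)\ge1$ be the rank of $\Gamma$ in this order. Define
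$$a(\Gamma)=\sum_{i\in\Pi(\Gamma)}\operatorname{rk}(i,\Gamma)^2,\qquad w(H)=\sum_{\Gamma\ni H}|\Gamma|\,a(\Gamma),\qquad\rho(z)=w(H_z)\frac{(\operatorname{diam}H_z)^2}{\operatorname{area}H_z}.$$
For a function $u$ on the vertices, define
$$\chi(H)=\sum_{\Gamma\ni H}\operatorname{osc}_{P(\Gamma)}u,\qquad g(z)=\chi(H_z)\frac{\operatorname{diam}H_z}{\operatorname{area}H_z}.$$
The function $g$ plays the role of $|\nabla u|$.

**Proposition 6.** There is $\delta_n=n^{-c}$ such that (a)–(c) hold with probability tending to one.

(a) Every edge at a vertex drawn in $B_{0.6}$ has its bundle in $[-n,n]$, and $\operatorname{diam}\hat e\le\delta_n$. For cells $H$ meeting $B_{1/2}$, we have $\operatorname{diam}H\ge n^{-C}$ and $\operatorname{diam}(H\cup\phi(P(H)))\le\delta_n$.

(b) If $\hat F\subset B_{1/2}$, then $\sum_{e\in F}(\operatorname{diam}\hat e)^2\le\int_{\hat F}\rho$.

(c) For every continuum $\mathcal C\subset B_{1/2}$, the graph $\bigcup_{H\cap\mathcal C\ne\emptyset}P(H)$ is connected. The oscillation of $u$ on it is at most $\sum_{H\cap\mathcal C\ne\emptyset}\chi(H)$. Moreover, $\int_{B_{1/2}}g^2/\rho\le C\mathcal E(u)$.

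(d) For each $p$ there are events $\Omega_n$ with $\mathbb P(\Omega_n)\to1$ such that $\mathbb E[(w(H_z)^p+\rho(z)^p)1_{\Omega_n}]$ is bounded uniformly in $n$ and $z\in B_{1/2}$.

*Proof.* **Good windows.** Fix a large $q$. Call two cells *close* if they contain times $s\le t$ such that, for some $k$,
$$\sqrt n\,\big(\max(Z^k_s,Z^k_t)-\min_{[s,t]}Z^k\big)\le3q .$$
Call a time interval *$q$-good* if the following hold in it.

1. The oscillation of $S-\sqrt nZ$ over the interval is at most $q$, and so is that of $\sqrt nZ$ over each cell.
2. Each cell contains at most $q$ letters, and any $q$ consecutive cells contain a letter.
3. Every vertex with $\mathsf T(v)$ inside the interval has $|T(v)|\le q$.
4. Each cell is close to at most $q^3$ cells of the interval.

Consider bundles inside a good interval. By condition 1, each cell of $\Gamma(v)$ is close to a cell meeting $\mathsf T(v)$. Likewise, each index in $\Pi(\Gamma)$ is active in a cell close to a cell of $\Gamma$. Closeness is symmetric, so conditions 2–4 give the following counts:
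$$|\Gamma|,\ |\Pi(\Gamma)|\le q^C,\quad\text{and each cell or index is used by at most }q^C\text{ such bundles.}\tag{6}$$

**Windows are likely to be good.** Fix a small $\zeta>0$. Let $J$ be a dyadic interval of $m\le n$ cells, and put $q=m^\zeta$. We claim that, for $J\ni\tau_z$ and every $p$,
$$\mathbb P(\Omega^0_n,\ J^*\text{ is not }q\text{-good})\le C_{p,\zeta}\,m^{-p}.\tag{7}$$

First let $J$ be independent of $W$, and fill its nine intervals with configurations $\omega^d$ with $|d|\le q^{1/4}$. Each condition then fails with probability $O(m^{-p})$ for every $p$:

- Condition 1 follows from (3) and Gaussian tails, since an interval of cells is a union of $O(\log m)$ dyadic intervals.
- Conditions 2 and 3 follow from (5), (S3), (S4) and a union bound.
- For condition 4, run $\sqrt nZ^k$ forward from the end of a cell, measured from its value there. Given condition 1, a close cell requires a visit to $[-4q,3q]$ before the first passage below $-4q$. After each visit, this passage occurs within $q^2$ cells with probability at least $c$. So the count is at most $Cq^2$ times a geometric variable. The backward direction is the same.

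There are only polynomially many choices of the vectors $d$, and failure for some choice is an event of the view. Lemma 4 and (4) now give (7).

The same estimates, applied directly to the true configuration, show that $[-n,n]$ is $n^\zeta$-good with probability tending to one. Let $\Omega_n$ be the intersection of this event with $\Omega_n^0$.

**Proof of (a).** Take $q=n^\zeta$. With probability tending to one, the following also hold: (2) with $\varepsilon=1/n$; the bound $|T(v)|\le q$ whenever $\mathsf T(v)$ meets $[-n,n]$; and no link joins $[-2\sqrt n,2\sqrt n]$ to the complement of $[-n/2,n/2]$. The last statement holds because each coordinate falls far below its minimum over the inner interval on both sides.

Close cells are joined by a set $\Gamma^k[s,t]$ of at most $q^3$ cells. Start at a time in $\eta^{-1}(B_{0.7})$ and follow at most $q$ links. The image moves by at most $q^Cn^{-c}$, so we never leave $\eta^{-1}(B_{0.8})$. Hence the relevant sets $\mathsf T(v)$ lie in $[-\sqrt n,\sqrt n]$. For small $\zeta$, the diameter bounds follow from (2) and (6).

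**Proof of (b).** By connectedness, $(\operatorname{diam}\hat e)^2\le|\Gamma(e)|\sum_{H\in\Gamma(e)}(\operatorname{diam}H)^2$. Sum over $e\in F$.

**Proof of (c).** The graphs $P(\Gamma)$ with $\Gamma\ni H$ share a tile, so $\operatorname{osc}_{P(H)}u\le\chi(H)$. The graphs $P(H)$ of adjacent cells intersect. This proves connectedness and the oscillation bound.

Two applications of Cauchy–Schwarz give
$$\sum_H\frac{\chi(H)^2}{w(H)}\le\sum_\Gamma\frac{(\operatorname{osc}_{P(\Gamma)}u)^2}{a(\Gamma)}\le\sum_\Gamma\sum_{i\in\Pi(\Gamma)}\frac{(\operatorname{osc}_{K_i}u)^2}{\operatorname{rk}(i,\Gamma)^2}\le C\mathcal E(u).$$
The left side dominates $\int_{B_{1/2}} g^2/\rho$.

**Proof of (d).** Let $J^m$ be the dyadic interval of $m\le n$ cells containing $\tau_z$. By Lemma 5(b) and (c), there is $\beta>0$, independent of $\zeta$, such that with probability at least $1-Cm^{-\beta}$,
$$\text{no connected set of fewer than }m^\beta\text{ cells containing }H_z\text{ leaves }J^m.\tag{8}$$

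Fix a large dyadic $m$ and work on $\Omega_n$. Except with probability $C_\zeta m^{-\beta}$, for every dyadic $m'\in[m,n]$, statement (8) holds at scale $m'$ and $(J^{m'})^*$ is $m'^\zeta$-good.

On this event, suppose a bundle containing $H_z$ has range in $(m',2m']$, where $m\le m'\le n/2$. By (6), it has at most $(2m')^{C\zeta}$ cells. For small $\zeta$ this contradicts (8). Larger ranges are excluded in the same way, using goodness of $[-n,n]$.

So all bundles containing $H_z$ have range at most $m$. Every bundle entering the definition of $w(H_z)$ then lies in $(J^m)^*$, and (6) gives $w(H_z)\le m^{C\zeta}$. On $\Omega_n$ we always have $w\le n^{C\zeta}$. Therefore
$$\mathbb P(\Omega_n,\ w(H_z)>\lambda)\le C_\zeta\,\lambda^{-\beta/(C\zeta)}.$$
Take $\zeta$ small and use Lemma 5(a). ∎

## 6. Homogenization

For $I\in\mathcal D$, $f\in C(I)$ and $\delta>0$, define
$$\mathsf e_n(I,f,\delta)=\min\{\mathcal E(u;M_I):\ |u(v)-f(\min\mathsf T(v))|\le\delta\text{ on }M_I\}.$$
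This depends only on the configuration in $I$.

Every sequence of values of $n$ has a subsequence along which the following converge jointly in law:

- the continuum data $(h,\eta,\mathcal D)$ and the rescaled walk;
- the numbers $\mathsf e_n(I,f,\delta)\in[0,\infty]$, for rational $\delta$ and for $f$ in a countable dense subset of $C[0,1]$, transported to $I$;
- the measures $\rho\,dz$ on $B_{1/2}$, the norms $\|\rho\|_p$ for $p\in\mathbb N$, and the other tight random constants used below.

Pass to an almost surely convergent representation, in which Proposition 6(a)–(c) holds for all large $n$. The copy of the continuum data now depends on $n$. However, it converges together with any prescribed countable family of measurable functions of it, such as $\mu$, the sets $\eta(I)$ and $\partial\eta(I)$, and the law of $\mathcal B$. We therefore do not distinguish it from its limit.

The functions $\rho$ converge weakly in every $L^p$, $p<\infty$, to some $\bar\rho$. By Fatou's lemma, $\mathbb E\int\bar\rho^2<\infty$.

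### 6.1 Compactness and gluing

Call a sequence $(u_n)$ *bounded* if the energies $\mathcal E(u_n)$ are bounded and the $u_n$ are uniformly bounded on vertices drawn in $B_{0.6}$. Let $\bar u_n(z)$ be the value of $u_n$ at a chosen vertex of $P(H_z)$.

**Lemma 7.** For a bounded sequence, $g_n$ is bounded in $L^{3/2}(B_{1/2})$, and $\chi_n(H_z)\to0$ in measure. A subsequence of $\bar u_n$ converges in $L^1(B_{1/4})$ to a function $u\in W^{1,1}$.

*Proof.* By Hölder's inequality, $\int g^{3/2}\le(\int g^2/\rho)^{3/4}(\int\rho^3)^{1/4}$. Also $\chi(H_z)\le C\delta_ng(z)$.

The set of $z$ for which the segment $[z,z+y]$ meets $H$ has area at most $C(|y|+\delta_n)\operatorname{diam}H$. Hence, for $U\subset B_{1/3}$ and small $y$, Proposition 6(c) gives
$$\int_U|\bar u_n(z+y)-\bar u_n(z)|\,dz\le C(|y|+\delta_n)\int_{U+B_{|y|+\delta_n}}g_n .$$
The Kolmogorov–Riesz theorem gives compactness. In the limit, the distributional gradient of $u$ is bounded by a constant times a weak limit of $g_n$. ∎

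**Lemma 8 (gluing).** Fix $n$ and a $\Lambda$-Lipschitz function $f:\mathbb C\to\mathbb R$. Take finitely many non-overlapping intervals $I$ with $\eta(I)\subset B_{1/4}$, and functions $u_I$ on $M_I$ with $|u_I-f\circ\phi|\le\delta_I$. Let $O$ be the set of points $z$ lying in some $\eta(I)$ such that every blob $\hat e\ni z$ has distance more than $\delta_I$ from $\partial\eta(I)$.

Then there is a function $\tilde u$, equal to $f\circ\phi$ off $\bigcup M_I$ and within $\delta_I$ of it on $M_I$, such that whenever $\hat F\subset B_{1/2}$,
$$\mathcal E(\tilde u;F)\le\sum_I\mathcal E(u_I;F\cap M_I)+(1+\Lambda)^2\int_{\hat F\setminus O}\rho .$$

*Proof.* Let $d(v)$ be the distance from $\hat v$ to the complement of $\bigcup_I\operatorname{int}\eta(I)$. If $d(v)>0$, then $\hat v$ lies in the interior of a single $\eta(I)$, so $v\in M_I$. In that case, let $\tilde u(v)$ be the median of $u_I(v)$ and the two numbers $f(\phi(v))\pm d(v)$. Otherwise put $\tilde u(v)=f(\phi(v))$.

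Along an edge $e$, the function $d$ changes by at most $\operatorname{diam}\hat e$. So the increment of $\tilde u$ is at most the larger of $(1+\Lambda)\operatorname{diam}\hat e$ and, if $e\in M_I$, the increment of $u_I$. If $\hat e$ meets $O$, then $\tilde u=u_I$ at both ends of $e$. Apply Proposition 6(b) to the remaining edges. ∎

### 6.2 The limiting energy

**Proposition 9.** There is a deterministic $\sigma\in(0,\infty)$, independent of the subsequence, such that the following hold almost surely.

(a) For each $f\in C_c^1(\mathbb C)$ there are functions $f_n$ with $f_n-f\circ\phi\to0$ uniformly, vanishing outside an $o(1)$-neighbourhood of $\operatorname{supp}f$, such that for every compact $A\subset B_{1/4}$,
$$\limsup_n\mathcal E(f_n;\{e:\hat e\cap A\ne\emptyset\})\le\sigma\int_A|\nabla f|^2 .$$

(b) If $(u_n)$ is bounded and $\bar u_n\to u$ in $L^1(B_{1/4})$, then $\liminf\mathcal E(u_n)\ge\sigma\int_{B_{1/4}}|\nabla u|^2$.

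(c) For such $(u_n)$ and for $f\in C_c^\infty(B_{1/4})$, we have $\mathcal E(u_n,f_n)\to\sigma\int\nabla u\cdot\nabla f$.

*Proof.* **Step 1: an additive limit.** For $f\in C(I)$, put
$$\mathsf e(I,f)=\lim_{\delta\downarrow0}\limsup_n\mathsf e_n(I,f,\delta).$$
Approximate $f$ from the countable dense set. This shows that $\liminf_n$ gives the same value, and that $\mathsf e(I,\cdot)$ is determined by the limits attached to $I$. The function $\mathsf e(I,\cdot)^{1/2}$ is a seminorm, possibly taking the value $\infty$, which vanishes on constants.

Let $\eta(I)\subset B_{1/4}$ and $f\in C^1$. Proposition 6(b) gives
$$\mathsf e(I,f\circ\eta)\le\sup_{\eta(I)}|\nabla f|^2\int_{\eta(I)}\bar\rho .\tag{9}$$
Moreover, $\mathsf e(I,f\circ\eta)$ is the sum of its values on the two halves of $I$. One inequality follows by restriction. The other follows from Lemma 8, because the boundaries of the two halves have zero area.

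Fix a vector $p\in\mathbb R^2$ and write $J_k=J_z(2^{-k})$. By additivity, (9) and martingale convergence,
$$\mathsf e(I,p\cdot\eta)=\int_{\eta(I)}A_p,\qquad A_p(z)=\lim_k\frac{\mathsf e(J_k,p\cdot\eta)}{\operatorname{area}\eta(J_k)}.$$

**Step 2: the density is constant.** Given $\mathcal D$, the configurations in the intervals of length $2^{-k}$ are i.i.d. In the limit, the pairs formed by $\mathsf e(J,\cdot)$ and the increments $Z|_J$ are therefore i.i.d. The rotation in (F1) is independent of all of them.

Let $\mathcal F=\sigma(h,\eta,\mathcal D)$. It follows that, given $\mathcal F$, the functionals $\mathsf e(J,\cdot)$ are independent, and the law of each depends only on $Z|_J$. Subdividing $I$ and using (9), we get
$$\operatorname{Var}\big(\mathsf e(I,p\cdot\eta)\mid\mathcal F\big)\le|p|^4\max_{J\subset I,\ |J|=2^{-k}}\operatorname{area}\eta(J)\;\mathbb E\Big[\int\bar\rho^2\,\Big|\,\mathcal F\Big].$$
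The right side tends to $0$ as $k\to\infty$. So $\mathsf e(J_k,p\cdot\eta)$ equals its conditional mean, which has the form $\Phi_k(Z|_{J_k},\,p\cdot\eta|_{J_k})$. Here $\Phi_k$ is deterministic. In its second argument it is homogeneous of degree two and invariant under adding constants.

By (F3), for almost every $z$, the variable $A_p(z)$ is thus a fixed function of two objects. One is the germ of $(h,h^{\rm IG})$ at $z$. The other is the tail of the binary digits of the position of $\tau_z$ in $J_0$. These are independent and trivial, so $A_p(z)$ is almost surely constant.

The laws of the germs of $h(z+e^{i\theta}\cdot)$, for $z\ne0$ and $\theta\in\mathbb R$, are mutually absolutely continuous. The law of the curve is invariant under the same maps. So the constant depends neither on $z$ nor on the direction of $p$, and $A_p=\sigma|p|^2$ for a deterministic $\sigma<\infty$.

Approximate $f\in C^1$ by affine functions on short intervals. Additivity, the seminorm property and (9) give
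$$\mathsf e(I,f\circ\eta)=\sigma\int_{\eta(I)}|\nabla f|^2 .\tag{10}$$

**Step 3: proof of (a)–(c).** For (a), take all $I\in\mathcal D$ of length $2^{-k}$ with $\eta(I)\subset B_{1/4}$. Glue minimizers with vanishing tolerance by Lemma 8, choosing $u_I=0$ when $f\circ\eta$ vanishes on $I$. Then let $k\to\infty$ slowly with $n$, and use (10).

For (b), recall that $u\in W^{1,1}$ agrees with a $C^1$ function $f$ on a set $A\subset B_{1/4}$ of almost full measure [EG, §6.6]. Let $\Lambda$ be the Lipschitz constant of $f$. Let $U$ be a finite union of sets $\eta(I)\subset B_{1/4}$, with the $I\in\mathcal D$ non-overlapping.

Truncate $u_n$ at the levels $f\circ\phi\pm\delta$. If the truncation changes an endpoint of $e$, then $|\bar u_n(z)-f(z)|+\chi_n(H_z)>\delta/2$ for almost every $z\in\hat e$, once $n$ is large. This quantity tends to zero in measure on $A$. By Proposition 6(b),
$$\sum_I\mathsf e_n(I,f\circ\eta,\delta)\le\mathcal E(u_n)+\Lambda^2\int_{U\setminus A}\bar\rho+o(1).$$
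Let $n\to\infty$, then $\delta\to0$, and use (10). Then let $U\to A$ in measure. Since $\nabla u=\nabla f$ almost everywhere on $A$, enlarging $A$ proves (b).

For (c), apply (b) to $f_n+tu_n$, use (a), and let $t\to0$ from both sides.

If $\sigma=0$, then (a) gives a nonconstant limit of functions with vanishing energy. This contradicts the translation estimate in Lemma 7. Hence $\sigma>0$.

**Step 4: uniqueness of $\sigma$.** Let $\sigma$ and $\sigma'$ arise from two subsequences, and fix $\delta>0$. Call an interval $J$ *efficient* if there is $u:M_J\to\mathbb C$ with
$$|u-\phi|\le\delta\operatorname{diam}\eta(J),\qquad\mathcal E(u;M_J)\le(2\sigma+\delta)\operatorname{area}\eta(J).$$
This property depends only on the configuration in $J$ and on $\eta|_J$ modulo similarities.

Apply (a) to the two coordinate functions along the first subsequence. For any $s_n\in[s,2s]$, the interval $[0,s_n]$ is efficient with limiting probability at least $\mathbb P(\eta([0,2s])\subset B_{1/4})$. Now let $s\to0$ slowly and rescale time. We obtain $m_k\to\infty$ such that, at any rates in $[m_k,2m_k]$, the interval $[0,1]$ is efficient with probability tending to one. This holds even with $\delta/2$ in place of $\delta$, in a coupling where the rescaled walk approaches $Z$.

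Fix $d$ and fill each unit interval with $\omega^d$. By (5), this configuration is locally close to Poisson in total variation. By (3), its rescaled walk approaches $Z$. Changing the coupling as in Section 2, we find that $\omega^d_{[0,1]}$ is also efficient with probability tending to one. This is an event of the view.

Now let $n$ be arbitrary, and choose the dyadic $\varepsilon$ with $n\varepsilon\in[m_k,2m_k)$. Lemma 4 and (4) give
$$\lim_k\limsup_n\sup_{z\in B_{1/8}}\mathbb P(J_z(\varepsilon)\text{ is not efficient})=0 .$$

Glue the real and imaginary parts over the efficient intervals of length $\varepsilon$, using Lemma 8. Apart from an event of vanishing probability, a point $z\in B_{1/8}$ lies outside $O$ only in one of three cases, where $J=J_z(\varepsilon)$:

- $J$ is not efficient.
- $\operatorname{dist}(z,\partial\eta(J))\le2\delta\operatorname{diam}\eta(J)$. By Lemma 5(c), this has probability at most $C\delta^c$.
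- The second case fails, but a blob through $z$ has diameter more than $\delta\operatorname{diam}\eta(J)$. Such a blob has at most $w(H_z)$ cells. By Lemma 5(b) and Proposition 6(d), the probability tends to zero as $n\to\infty$ and then $k\to\infty$.

For $I\in\mathcal D$ with $\eta(I)\subset B_{1/8}$, the glued function is within $o(1)$ of $\phi$ as $n\to\infty$. Its energy on $M_I$ is at most
$$(2\sigma+\delta)\operatorname{area}\eta(I)+8\int_{B_{1/8}\setminus O}\rho .$$
For large $k$ and $n$, the last term has mean at most $C\delta^c$ on $\Omega_n$, by Cauchy–Schwarz. Compare with (10) along the second subsequence and let $\delta\to0$. This gives $\sigma'\le\sigma$, and symmetry gives equality. ∎

## 7. The random walk

Put $\mu_n(v)=\deg(v)/n$, and let $\mathcal L_n$ be the generator of $X_{nt}$. Then $\mathcal E(u,f)=-\langle\mathcal L_nu,f\rangle_{\mu_n}$. By the ergodic theorem and Proposition 6(a), $\phi_*\mu_n\to2\alpha\mu$ on $B_{1/2}$.

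In this section $C$ may be random, but it is tight in $n$. For $x\in B_{1/4}$ and $r\le1/4$,
$$\mu_n\{\phi\in B_r(x)\}\le C(r+\delta_n)^c.\tag{11}$$
Indeed, every edge counted here has a tile whose letter lies in a cell inside $B_{r+\delta_n}(x)$. There are at most $2n\,\mu(B_{r+\delta_n}(x))$ such cells. The squared letter counts of the cells in $\mathbb D$ sum to at most $Cn$. Cauchy–Schwarz and (F4) now give (11).

### 7.1 Green function and Poisson equation

Let $D=B_{1/8}$. Let $G(x,y)$ be the expected time that $X$, started at $x$, spends at $y$ before its drawing leaves $D$, divided by $\deg y$.

**Lemma 10.** For $x,y$ drawn in $D$, and $r=|\phi(x)-\phi(y)|$,
$$G(x,y)\le C\int_{B_{1/2}}\frac{\rho(z)\,dz}{(|z-\phi(x)|+r+n^{-C})^2},\tag{12}$$
with deterministic constants. Consequently, for $j=1,2$,
$$\sup_x\sum_{y:\,|\phi(y)-\phi(x)|\le R}G(x,y)^j\mu_n(y)\le C(R+\delta_n)^c.\tag{13}$$

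*Proof.* Assume $\lambda=G(x,y)>0$, and put $u=\min(G(x,\cdot),\lambda)$. Then $\mathcal E(u)\le\mathcal E(u,G(x,\cdot))=\lambda$. By the maximum principle, $u=\lambda$ along a path from $x$ to $y$. The blobs of this path contain a continuum in $\overline{B_r(\phi(x))}$ that joins $\phi(x)$ to a boundary point $x'$.

Choose an apex at distance $3r$ from $\phi(x)$, in a direction perpendicular to $x'-\phi(x)$. The rays from the apex in an angle of size $\arctan(1/3)$ all meet the continuum. Pick one uniformly and follow it outward, from a meeting point to $\partial B_{1/4}$. If $r=0$, take a uniform ray from $\phi(x)$.

This segment meets a given cell $H$ with probability at most
$$\frac{C\operatorname{diam}H}{|z-\phi(x)|+r+\operatorname{diam}H}\qquad\text{for every }z\in H .$$
The function $u$ takes both values $\lambda$ and $0$ on the graphs $P(H)$ along the segment. Averaging Proposition 6(c) gives
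$$\lambda\le C\int\frac{g(z)\,dz}{|z-\phi(x)|+r+n^{-C}} .$$
Cauchy–Schwarz and $\int g^2/\rho\le C\lambda$ prove (12).

Since $\rho$ is bounded in every $L^p$, Hölder's inequality gives $G(x,y)\le C_\zeta(r+n^{-C})^{-\zeta}$ for each $\zeta>0$. Sum over dyadic annuli using (11) to obtain (13). ∎

**Lemma 11.** Let $(u_n)$ be a bounded sequence such that $\psi_n=-\mathcal L_nu_n$ is uniformly bounded on the vertices drawn in $D$. Then along a subsequence the following hold.

- $\phi_*(\psi_n\mu_n)\to2\alpha\psi\mu$ on $D$, for a bounded function $\psi$.
- $u_n-u\circ\phi\to0$ locally uniformly in $D$, where $u$ is continuous and $-\sigma\Delta u=2\alpha\psi\mu$.

If the $u_n$ vanish outside $D$, then $u\in C_0(D)$ and the convergence is uniform.

*Proof.* Extract limits using Lemma 7. Proposition 9(b) gives $u\in H^1(B_{1/4})$, and Proposition 9(c) gives the equation. Since $\mu(B_r(x))\le Cr^c$, Green potentials of bounded multiples of $\mu$ lie in $C_0(D)$. So $u$ is continuous. In the last case $u\in H^1_0(D)$, so $u$ is such a potential.

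It remains to show that $u_n(x_n)\to u(x)$ when $\phi(x_n)\to x$. Here $x\in D$, or $x\in\overline D$ in the last case. For a cell $H\subset B_{1/2}$, let $H^+$ be a ball of radius $2\operatorname{diam}H$ centred in $H$, and put
$$\tilde g_n=\sum_H\frac{\chi_n(H)}{\operatorname{diam}H}\,1_{H^+}.$$
For $\varphi\ge0$ we have $\int\tilde g_n\varphi\le C\int g_n\,\mathcal M\varphi$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. So $\tilde g_n$ is bounded in $L^{3/2}$.

Fix a small $R$. By Fatou's lemma, there are a radius $r\in(R/2,R)$ and a further subsequence such that, on the circle $\partial B_r(x)$, $\tilde g_n$ is bounded in $L^{3/2}$ and $\bar u_n\to u$ in $L^1$.

The sum of $\chi_n(H)$ over the cells meeting an arc is at most the integral of $\tilde g_n$ over that arc, lengthened by $\delta_n$ at each end. It is therefore uniformly small on short arcs. Hence $u_n-u\circ\phi\to0$ uniformly on the graphs $P(H)$ of the cells meeting the circle. These graphs contain every edge that leaves $B_r(x)$.

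Start the walk at $x_n$ and stop it on leaving $B_r(x)\cap D$. Optional stopping and (13) give
$$\limsup_n|u_n(x_n)-u(x)|\le\operatorname{osc}_{B_R(x)}u+CR^c .$$
This argument applies within every subsequence. Let $R\to0$. ∎

### 7.2 Proof of Theorem 1

**(a)** Put $\mathsf s=\sigma/\alpha$. Let $\mathcal G$ be the Green operator of $\mathcal B_{\mathsf st}$ killed on leaving $D$. It maps bounded functions into $C_0(D)$, and the paths are continuous. So the killed process is Feller, and its generator sends $\mathcal G\psi$ to $-\psi$, with domain $\mathcal G(C_0(D))$.

For $\psi\in C_0(D)$, let
$$u_n(x)=\sum_yG(x,y)\,\psi(\phi(y))\,\mu_n(y).$$
Then $\mathcal L_nu_n=-\psi\circ\phi$ in $D$. By (13), $u_n$ is uniformly bounded, and so is $\mathcal E(u_n)=\langle u_n,\psi\circ\phi\rangle_{\mu_n}$. Lemma 11 gives $u_n-(\mathcal G\psi)\circ\phi\to0$ uniformly.

Thus the generators converge in the supremum norm. By [EK, Theorems 1.6.1 and 4.2.11], the killed processes converge in law whenever their starting points converge. Since $\sigma$ does not depend on the subsequence, this proves (a) for paths stopped on leaving $B_{1/10}$. By Section 2, it holds in every coupling.

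Finally, apply this to the rescaled cone of (F2), at rate $\beta n$. The disc $B_{1/10}$ becomes $B_{R_\beta/10}$. Let $\beta\to\infty$.

**(b)** Let $r_n(x,y)$ be the kernel of $(1-\mathcal L_n)^{-1}$ with respect to $\mu_n$. Fix $y$ drawn in $B_{1/32}$. Let $\mathsf m$ be the maximum of $r_n(x,y)$ over the vertices $x$ drawn within $\delta_n$ of $\partial B_{1/16}$.

A walk from outside $D$ must visit one of these vertices before reaching $y$. With $\tau$ the exit time of $\phi(X_{nt})$ from $D$, we therefore have
$$r_n(x,y)\le G(x,y)+\mathsf m\,\mathbf E_x e^{-\tau}.$$
Near $\partial B_{1/16}$, we have $G\le C$ by (12), and $\mathbf E_xe^{-\tau}\le1-1/C$ by (a). Hence $\mathsf m\le C$ and $r_n\le G+C$.

Since $\sum_xr_n(x,y)\mu_n(x)=1$, (13) shows that $r_n(\cdot,y)$ is bounded in $L^2(\mu_n)$. By scaling, this holds for $y$ drawn in any compact set.

The heat kernel $q_n(x,y)=n\,\mathbf P_x(X_{nt}=y)/\deg y$ satisfies
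$$q_n(x,y)=\big\langle r_n(x,\cdot),\,(1-\mathcal L_n)^2e^{t\mathcal L_n}\,r_n(y,\cdot)\big\rangle_{\mu_n}.$$
By the spectral theorem, $q_n$, $\mathcal L_nq_n$ and $\mathcal E(q_n(x,\cdot))$ are locally uniformly bounded.

Let $\phi(x_n)\to x$. By Lemma 11 and scaling, $q_n(x_n,\cdot)$ has locally uniform subsequential limits. By (a), each limit is a continuous density of $\mathcal B_{\mathsf st}$, started from $x$, with respect to $2\alpha\mu$. Such a density is unique, since $\mu$ has full support. The sequence $x_n$ was arbitrary, so the limit is jointly continuous and the convergence is locally uniform in both variables.

Finally, $\mathbf p_t(0,0)=\int\mathbf p_{t/2}(0,\cdot)^2\,d\mu>0$.

**(c)** The resistance from $o$ to the vertices drawn outside $D$ is $G(o,o)$. Since $0\in\hat o$, we may use rays from $0$ in the proof of (12). Proposition 6(d) then bounds $G(o,o)$ by a variable with mean $O(\log n)$ on $\Omega_n$.

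For the lower bound, truncate $\log|z|$ at the radii $\delta_n^{1/2}$ and $1/8$, and normalize it to run from $0$ to $1$. Apply Proposition 6(b) on dyadic annuli. The energy of this test function is bounded by a variable with mean $O(1/\log n)$ on $\Omega_n$. So $G(o,o)/\log n$ is tight in $(0,\infty)$.

With high probability, the graph ball of radius $1/(20\delta_n)$ around $o$ is drawn in $D$. By (11), every path from $o$ to graph distance $n^2$ leaves $D$. Monotonicity of the resistance completes the proof. ∎

### 7.3 Proof of Corollary 2

By Proposition 6 and scaling, any fixed curve in the plane is followed within $o(1)$ by a path in $M$. So vertices drawn in a compact set disjoint from $\overline U$ are joined, off $C_n$, to the infinite connected graph $\bigcup_{i>Tn}K_i$ for large $T$. They therefore lie outside $C_n$.

Vertices drawn in a compact subset of $U$ are joined to one another, and to $o$, off $C_n$. They lie inside $C_n$. Otherwise the triangles inside $C_n$, whose drawings are small, would contract $\phi_n(C_n)$ in $\mathbb C\setminus\{0\}$.

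So the walk hits $C_n$ between its exits from a slightly smaller and a slightly larger domain. Jordan domains are regular for Brownian motion. By Theorem 1(a), the drawn hitting point converges in law to the Brownian exit point from $U$, uniformly in the starting vertex.

Starting from $o$, this shows that the positions of the boundary vertices converge uniformly to the values of $F$, because harmonic measure has no atoms. The position of an interior vertex is the expected position of its hitting point. Since $F$ is harmonic, these positions also converge uniformly to the values of $F$. The statement about measures follows from $\phi_*\mu_n\to2\mu$. ∎
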